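# The local Calderón problem for bounded potentials, and recovery of a semilinear equation from one boundary point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded complex matrix potential is determined by its Dirichlet-to-Neumann map on an arbitrary open piece of the boundary, in every dimension $n\ge2$. We then show that, for a semilinear Schrödinger or polyharmonic equation, the normal derivative at one boundary point determines both the potential and the nonlinearity. The inputs may be supported in an arbitrarily small set, and no analyticity is assumed. This answers the main uniqueness question of Fu, Li, Liu and Zhang.

## 1. Results

Throughout, $\Omega\subset\mathbb R^n$, $n\ge 2$, is a bounded connected open set, and $\Gamma\subset\partial\Omega$ is any nonempty relatively open set.

### The linear problem

Let $\partial\Omega$ be Lipschitz. For $V\in L^\infty(\Omega;\mathbb C^{M\times M})$ such that $0$ is not a Dirichlet eigenvalue of $-\Delta+V$, let $\Lambda_V$ be the Dirichlet-to-Neumann map.

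**Theorem 1.** *If $\Lambda_{V_1}f=\Lambda_{V_2}f$ on $\Gamma$ for all $f\in H^{1/2}(\partial\Omega)^M$ supported in $\Gamma$, then $V_1=V_2$ in $\Omega$.*

**Corollary 2.** *Let $q,q_1,q_2\in L^\infty(\Omega)$, and assume that the boundary problems below are uniquely solvable.*

(i) *Let $m\ge1$. The traces $\partial_\nu\Delta^iu|_\Gamma$, $i<m$, of the solutions of $(-\Delta)^mu+qu=0$ with prescribed Navier data $((-\Delta)^iu|_{\partial\Omega})_{i<m}$ supported in $\Gamma$ determine $q$.*

(ii) *The products $u_1u_2$, where $\Delta u_j=q_ju_j$ and $u_j|_{\partial\Omega}$ is supported in $\Gamma$, span a dense subspace of $L^1(\Omega)$.*

*Proof.* For (i), the vector $((-\Delta)^iu)_{i<m}$ solves a Schrödinger system with $q$ as an entry. For (ii), suppose that $Q\in L^\infty$ annihilates the products. By Green's formula, $\begin{pmatrix}q_1&Q\\0&q_2\end{pmatrix}$ and $\begin{pmatrix}q_1&0\\0&q_2\end{pmatrix}$ have the same local data, so $Q=0$. ∎

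### The single-point problem

Now let $\partial\Omega$ be smooth and fix any $x_0\in\partial\Omega$. Consider
$$(-\Delta)^mu+qu=F(x,u)\ \text{ in }\Omega,\qquad ((-\Delta)^iu|_{\partial\Omega})_{0\le i<m}=f .$$
Here $q\in L^\infty(\Omega)$ and $F\in C^\infty(\overline\Omega\times I)$ are real, $I$ is an open interval containing $0$, and $F(x,0)=\partial_sF(x,0)=0$. We assume that $0$ is not a Navier eigenvalue of $(-\Delta)^m+q$.

Fix $p>n$. For $\varepsilon$ small and $\|f\|_{C^{2m}}<\varepsilon$, the implicit function theorem gives a unique small solution $u_f\in W^{2m,p}$. It depends smoothly on $f$, and the linearized operator at $u_f$ is invertible.

**Theorem 3.** *Let $(q_1,F_1)$ and $(q_2,F_2)$ be as above, with $q_1,q_2$ smooth up to the boundary near some $y_*\in\Gamma$. Assume one of the following.*

(a) *$(m,n)\ne(1,2)$, $F_1$ does not vanish to infinite order at $(y_*,0)$, and $\mathcal F$ is the set of real $f\in C_c^\infty(\Gamma)^m$ with $\|f\|_{C^{2m}}<\varepsilon$.*

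(b) *$m=2$, $n\ge3$, $F_1(y_*,\cdot)$ does not vanish to infinite order at $0$, and $\mathcal F$ contains only those inputs that have the form $(f_0,0)$.*

*If $\partial_\nu u^1_f(x_0)=\partial_\nu u^2_f(x_0)$ for all $f\in\mathcal F$, then $q_1=q_2$, $u_f^1=u_f^2$ for $f\in\mathcal F$, and $F_1=F_2$ on*
$$\mathcal Z=\{(x,u^1_f(x)):x\in\Omega,\ f\in\mathcal F\}.$$
*In case (a), $\mathcal Z$ is a neighborhood of $\Omega\times\{0\}$. In either case, if the $F_j(x,s)$ are analytic in $s$, then $F_1=F_2$ everywhere.*

Values of $F$ outside $\overline{\mathcal Z}$ do not affect the data. Some nonlinearity is necessary, since uniqueness fails for $F=0$ [FLLZ, Section 7].

### Previous results

With full data, uniqueness for potentials goes back to Sylvester–Uhlmann [SU] and, in the plane, to Bukhgeim [B].

- For $n\ge3$, partial data results for bounded potentials restrict the geometry [KSU, I] or assume that the potential is known near the boundary [AU]. See also [UW] for strictly convex domains in $\mathbb R^3$. The biharmonic results [KLU, Y] have similar restrictions.
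- In the plane, arbitrary $\Gamma$ was treated in [IUY], and then for $W^{1,p}$ potentials, $p>2$, and for smooth systems (see [IY]).
- Corollary 2(ii) was known for $q_j=0$ [DKSU]. For analytic backgrounds see [BLU].
- Two recent OpenAI preprints [OA1, OA2] allow arbitrary $\Gamma$ when $n\ge3$. They recover $C^\infty$ metrics, hence $C^\infty$ conductivities, and $C^\infty$ rank-two unitary connections. Their argument bootstraps on derivatives of the difference of the coefficients.

Theorem 1 has a Euclidean principal part. It requires no smoothness, positivity or self-adjointness of the potential, and it includes $n=2$.

For point measurements, Salo and Tzou [ST] recovered the coefficient of a power nonlinearity when the linear part is known. Fu, Li, Liu and Zhang [FLLZ] recovered both $q$ and $F$ for $m=2$, assuming analyticity in $x$ or a finite-dimensional class of potentials. They asked about unrestricted smooth coefficients, local inputs, and inputs with one component. Theorem 3 addresses all three. We do not treat stability or inputs of the form $(0,g)$ alone.

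### Method and credit

The plan of the proof of Theorem 1 is that of [OA1]. One continues a mixed Green kernel towards the diagonal and controls its flux through shrinking spheres by comparing raising and lowering operators. No result of [OA1, OA2] is used.

Here the continuation is completed first, using conformal metrics of negative curvature, with no smallness assumption on $V_1-V_2$. The flux is then estimated through Euclidean multipole moments. The key Carleman estimate admits sources in divergence form, so the potentials are never differentiated.

Theorem 3 uses higher-order linearization [FO, LLLS] and boundary layers as in [FLLZ]. The new idea is to perform boundary determination at *nonzero* solutions $u_f$. Differentiating the resulting jets in $f$ yields the whole local Dirichlet-to-Neumann map.

Besides elliptic regularity we use Hörmander's estimate [H, Theorem 8.3.1]. Call $\varphi$ *admissible* if $\nabla\varphi\ne0$ and
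$$\varphi''(\nabla\varphi,\nabla\varphi)+\varphi''(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi|. \tag{1}$$
If this holds on a compact set, then $\tau^{3/2}\|e^{\tau\varphi}u\|\le C\|e^{\tau\varphi}\Delta u\|$ for $u$ supported there and $\tau$ large. This gives unique continuation and three-ball inequalities for systems $\Delta u=Vu$ with $V$ bounded. We write $\|\cdot\|_X$ for the $L^2(X)$ norm.

## 2. Continuation of the mixed Green kernel

### 2.1. Reduction to a local statement

A *Green kernel* for $V$ is a matrix function $G$ with $|G(x,y)|\le C|x-y|^{1-n}$ and
$$-\Delta_xG+V(x)G=\delta(x-y)\,\mathrm{Id}=-\Delta_yG+GV(y).$$
Dirichlet Green matrices have these properties. The bound follows by iterating the resolvent identity.

**Proposition 4.** *Let $D\subset\{x_n\ge0\}$ be a closed ball with $0\in\partial D$. Let $\mathcal U$ be a neighborhood of $0$ and $W=\mathcal U\setminus D$. Let $G_j$ be Green kernels on $\mathcal U\times\mathcal U$ for bounded potentials $V_j$. If $V_1=V_2$ on $W$ and $G_1=G_2$ on $W\times W$, then $V_1=V_2$ near $0$.*

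*Proof of Theorem 1 from Proposition 4.* Let $\Omega'$ be the union of $\Omega$ and a small ball centered on $\Gamma$, and extend $V_j$ by zero. The Dirichlet problems on $\Omega'$ are uniquely solvable if the ball is small enough. Otherwise, as the radius tends to $0$, normalized null solutions would subconverge to a nonzero null solution in $H_0^1(\Omega)$. Let $G_j$ be the Dirichlet Green matrices of $\Omega'$.

For $g$ supported in $\Omega'\setminus\overline\Omega$, replace $G_1g$ inside $\Omega$ by the $V_2$-solution with the same trace. This trace is supported in $\Gamma$, so by hypothesis the result is $G_2g$. Hence $G_1=G_2$ on $(\Omega'\setminus\overline\Omega)^2$.

Consider the largest open subset of $\Omega'$ on which $V_1=V_2$ a.e., and let $\mathcal W$ be a component that meets $\Omega'\setminus\overline\Omega$. Unique continuation in each variable gives $G_1=G_2$ on $\mathcal W\times\mathcal W$.

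If $\mathcal W\ne\Omega'$, some ball in $\mathcal W$ has a boundary point in $\Omega'\setminus\mathcal W$. Normalize it to be the unit ball, and put $x^*=x/|x|^2$. The Kelvin transform replaces $V_j$ and $G_j$ by $|x|^{-4}V_j(x^*)$ and $(|x||y|)^{2-n}G_j(x^*,y^*)$. After a rigid motion, Proposition 4 gives $V_1=V_2$ near that boundary point, a contradiction. ∎

We prove Proposition 4 in Sections 2–4. A *bisolution* is a matrix function $H\in L^2_{\rm loc}$ on an open subset of $\mathcal U\times\mathcal U$ with
$$\Delta_xH=V_1(x)H,\qquad \Delta_yH=HV_2(y).$$
Adding the equations gives unique continuation and $W^{2,p}_{\rm loc}$ regularity for all $p<\infty$. The $x$-derivatives of order at most two again solve the second equation. Thus $H$ is locally $W^{2,p}$ in $x$ with values in $W^{2,p}$ in $y$. In particular $H$ and $\nabla_xH$, together with their $y$-gradients, are continuous.

Off the diagonal, the formulas
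$$H_0=G_2\ \text{ on }W\times\mathcal U,\qquad H_0=G_1\ \text{ on }\mathcal U\times W$$
define a bisolution.

### 2.2. Two extension lemmas

The first lemma is the classical argument with doubly orthogonal bases (compare [Z, OA1]).

**Lemma 5.** *Let $X,Y$ be bounded domains, and let $E\Subset X$, $F\Subset Y$, $X'\subset X$, $Y'\subset Y$ be nonempty open sets. Suppose that*
$$\|u\|_{X'}\le C\|u\|_E^\theta\|u\|_X^{1-\theta},\qquad \|v\|_{Y'}\le C\|v\|_F^{\theta'}\|v\|_Y^{1-\theta'},\qquad \theta+\theta'>1,$$
*for all columns with $\Delta u=V_1u$ in $X$ and all rows with $\Delta v=vV_2$ in $Y$. If $H$ is a square integrable bisolution on $(E\times Y)\cup(X\times F)$, then some bisolution on $X'\times Y'$ equals $H$ on $X'\times(F\cap Y')$.*

*Proof.* Restriction to $E$ is injective on the space of $L^2(X)$ solutions. Inserting nested domains, it factors through arbitrarily many embeddings $H^1\to L^2$. Its singular values $s_k$ therefore decay faster than any power of $k$.

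Choose an orthonormal basis $e_k$ of this space that is orthogonal in $L^2(E)$, with $\|e_k\|_E=s_k$. The rows
$$h_k(y)=s_k^{-2}\int_Ee_k(x)^*H(x,y)\,dx$$
solve the second equation, and $\|h_k\|_Y\le Cs_k^{-1}$. On $X\times F$ we have $H=\sum e_kh_k$, so $\|h_k\|_F\le C$. Hence $\|e_k\|_{X'}\|h_k\|_{Y'}\le Cs_k^{\theta+\theta'-1}$, and the series converges in $L^2(X'\times Y')$. ∎

**Lemma 6.** *Let $f\ge0$ be smooth on $\mathbb R^n$ with $f''>0$, and let $d$ be the distance of $g=e^{2f}dx^2$. Suppose $d(x_1,y_1)=R>0$. Every bisolution defined in $\{d>R\}$ near $(x_1,y_1)$ extends to a neighborhood of that point.*

*Proof.* The curvature of a plane $\Pi$ is $-e^{-2f}(\operatorname{tr}_\Pi f''+|\nabla_{\Pi^\perp}f|^2)<0$. So $g$ is a Cartan–Hadamard metric, and $d$ is smooth off the diagonal.

At the midpoint of the geodesic from $y_1$ to $x_1$, exponentiate a small disc in the normal hyperplane to obtain a hypersurface $\Sigma$. The functions $\varphi=d(\cdot,\Sigma)-R/2$ near $x_1$ and $\psi=d(\cdot,\Sigma)-R/2$ near $y_1$ are smooth. Nearby geodesics cross $\Sigma$, so
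$$\varphi(x)+\psi(y)\le d(x,y)-R. \tag{2}$$

At $x_1$, the $g$-Hessian of $\varphi$ vanishes along the geodesic. On a nonzero normal vector it is the index form of a nonzero Jacobi field, which is positive. The left side of (1) is unchanged if the Euclidean Hessian is replaced by the Hessian of a conformal metric. Thus $\varphi$ is admissible near $x_1$, and likewise $\psi$ near $y_1$. Subtracting small quadratic terms, we make (2) strict except at $(x_1,y_1)$.

Take coordinates $z=(z_1,z')$ centered at $x_1$ with $z_1=\varphi$. Fix small $c,\rho>0$ such that the weight $z_1-c|z|^2$ is admissible for $|z|\le3\rho$. Choose $\delta,\eta>0$ with $3\delta<c\rho^2$ and $6\eta<c\delta^2$, and put
$$X=\{z_1>-\delta,\ |z|<3\rho\},\quad E=\{z_1>\delta,\ |z|<2\rho\},\quad X'=\{-\eta<z_1<2\delta,\ |z'|<\eta\}.$$
Let $\chi=1$ near $\{\eta-\delta\le z_1\le\delta,\ |z|\le\rho\}$, with support in $\{-\delta<z_1<\delta+\eta,\ |z|<2\rho\}$.

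On $\operatorname{supp}\nabla\chi$ the weight is at most $\eta-\delta$, except on a compact subset of $E$, where it is at most $\delta+\eta-c\delta^2$. On $X'\setminus E$ it is at least $-2\eta$. Hörmander's estimate for $\chi u$ and Caccioppoli's inequality give
$$\|u\|_{X'}\le Ce^{\tau(\delta-c\delta^2+3\eta)}\|u\|_E+Ce^{-\tau(\delta-3\eta)}\|u\|_X .$$
Optimizing in $\tau$ gives the inequality of Lemma 5 with $\theta=(\delta-3\eta)/(2\delta-c\delta^2)>1/2$.

Define $Y,F,Y'$ from $\psi$ in the same way, with the same constants. The closure of $(E\times Y)\cup(X\times F)$ lies in $\{d>R\}$, so Lemma 5 gives a bisolution on $X'\times Y'$. Each point of $(X'\times Y')\cap\{d>R\}$ is joined within this set to $X'\times(F\cap Y')$ by increasing the coordinate $\psi$. Hence the old and new bisolutions agree there. ∎

### 2.3. Continuation up to the diagonal

**Proposition 7.** *For a small ball $B$ centered at $0$ there is a bisolution $H$ on a neighborhood of $(\overline B\times\overline B)\setminus\{x=y\}$ such that $H(x,y)=G_2(x,y)$ for $x\notin D$.*

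*Proof.* **Initial extension.** Choose a cylinder $K=\{|x'|\le\rho,\ |x_n|\le\delta\}\subset\mathcal U$ whose boundary meets $D$ only in the relative interior of its top face. Let $Y'\Subset Y$ be thin connected neighborhoods of that face, and let $F\Subset Y'\cap W$ be a ball. The second inequality of Lemma 5 holds with some $\theta'>0$.

Let $E,X',X$ be the balls centered at $-te_n$ of radii $t,\ t+\eta,\ 2t$, with $t$ small. Hörmander's estimate with a radial weight gives the first inequality, with $\theta\to1$ as $\eta\to0$. So Lemma 5 gives a bisolution on $X'\times Y'$. It agrees with $H_0$ on their whole common domain, because that domain is connected. We extend $H_0$ to $Y'\times X'$ in the same way.

Choose $0<\delta'<\delta$ with $D\cap\{x_n\le\delta'\}\subset X'$. Then $H_0$ is defined near
$$\{(x,y)\in\partial(K^2):\ x\ne y,\ \min(x_n,y_n)\le\delta'\}. \tag{3}$$

**A family of metrics.** Let $\omega\ge0$ be smooth and convex, and positive exactly on $(-\infty,\delta')$. For $\lambda\ge0$ let $d_\lambda$ be the distance associated with $f=|x|^2+\lambda\omega(x_n)$. Fix $R>\operatorname{diam}K\cdot\max_Ke^{|x|^2}$ and put
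$$K_\lambda=\{(x,y)\in K^2:d_\lambda(x,y)\ge R\}.$$
These compact sets increase with $\lambda$. Using straight segments, we see that $K_0=\emptyset$ and that $K_\lambda\cap\partial(K^2)$ lies in (3).

Call $\lambda$ *good* if some bisolution near $K_\lambda$ equals $H_0$ near $K_\lambda\cap\partial(K^2)$. Its germ along $K_\lambda$ is unique. Indeed, moving $x$ along the geodesic ray away from $y$ joins any point of $K_\lambda$ to $\partial(K^2)$ within $K_\lambda$. The good parameters form an interval containing $0$, which is open in $[0,\infty)$ by compactness.

**The interval is closed.** Suppose all parameters below $\lambda$ are good. We obtain a bisolution $H$ on $\mathcal O=\{d_\lambda>R\}\cap\operatorname{int}(K^2)$. It agrees with $H_0$ near every point of $\partial(K^2)$ where $d_\lambda>R$.

We claim that each $P=(x_1,y_1)\in K_\lambda$ has a ball $B(P,3\epsilon_P)$ carrying a bisolution $H_P$ that agrees with $H$ on its intersection with $\mathcal O$. For interior $P$ this follows from Lemma 6, and we take the ball inside $\operatorname{int}(K^2)$.

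If, say, $y_1\in\partial K$, take $H_P=H_0$. From a nearby point of $\mathcal O$, move $y$ linearly to $y_1$ while moving $x$ a distance $C|y-y_1|$ in the direction $\nabla_xd_\lambda(P)$. For large $C$, $d_\lambda$ increases along this short path, and the path reaches $\partial(K^2)$. Unique continuation along it proves the claim.

Suppose $B(P,\epsilon_P)$ meets $B(P',\epsilon_{P'})$, with $\epsilon_P\le\epsilon_{P'}$. Then $B(P,\epsilon_P)\subset B(P',3\epsilon_{P'})$. Either both centers lie in $\partial(K^2)$, or $P$ is interior and its ball meets $\mathcal O$. In both cases $H_P=H_{P'}$ on $B(P,\epsilon_P)$. So the $H_P$ glue, and $\lambda$ is good.

**Conclusion.** Every $\lambda$ is good, and $d_\lambda(x,y)\to\infty$ whenever $x\ne y$ and $x_n<\delta'$. For $x\in W\cap\operatorname{int}K$ with $x_n<\delta'$, the function $H(x,\cdot)$ equals $G_2(x,\cdot)$ near $\partial K$, and hence on $K\setminus\{x\}$. ∎

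So far we have no bound on the singularity of $H$ at the diagonal. The next two sections provide one.

## 3. A Carleman estimate for multipole moments

Give $\mathbb S=\{\zeta\in\mathbb C^n:\zeta\cdot\zeta=0,\ |\zeta|^2=2\}$ its $O(n)$-invariant probability measure. Let $\mathcal H_k$ be the space of harmonic homogeneous polynomials of degree $k$, and $d_k$ its dimension. We regard $\mathcal H_k$ as a subspace of $L^2(\mathbb S)$, with norm $|\cdot|$ and orthogonal projection $\Pi_k$. A homogeneous polynomial equals its harmonic part on $\mathbb S$, so $\zeta_j\mathcal H_k\subset\mathcal H_{k+1}$.

Put $\alpha=n/2-1$ and
$$b_k=\sqrt{(k+\alpha)(k+2\alpha)}\quad(k\ge0),\qquad b_{-1}=0,$$
except that $b_0=1/2$ when $n=2$. The sequence $b_k$ increases and $b_k\asymp k+1$. Thus
$$\mathcal Q_k(U)=b_k^2|\bar\zeta\cdot U|^2-b_{k-1}^2|\Pi_{k-1}(\bar\zeta\cdot U)|^2,\qquad U\in\mathcal H_k^n,$$
is a nonnegative quadratic form.

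**Lemma 8.** *For $\xi\in\mathbb R^n$ and $g\in\mathcal H_k$ we have $\mathcal Q_k(\xi g)\asymp(k+1)|\xi|^2|g|^2$, uniformly in $k$.*

*Proof.* If $n=2$, then $\bar\zeta\cdot\xi$ has modulus $|\xi|$ on $\mathbb S$, and $(\bar\zeta\cdot\xi)g\in\mathcal H_{k-1}$ for $k\ge2$. The claim follows from $b_k^2-b_{k-1}^2\asymp k+1$.

Let $n\ge3$ and $s=k+\alpha$. Let $|\cdot|_F$ be the Fischer norm, for which multiplication by $z_j$ is adjoint to $\partial_{z_j}$. Schur orthogonality gives $|g|^2=\nu_k|g|_F^2$, where
$$\nu_k=\frac{2^k}{k!\,d_k},\qquad k!\,d_k=\frac s\alpha(2\alpha)_k,\qquad\text{so}\quad b_k^2\,\frac{\nu_{k+1}}{\nu_k}=\frac{2s^2}{s+1}.$$
The harmonic part of $(\xi\cdot z)g$ is $(\xi\cdot z)g-|z|^2\partial_\xi g/(2s)$. Its squared Fischer norm is $|\xi|^2|g|_F^2+(1-1/s)|\partial_\xi g|_F^2$. By adjointness, $\Pi_{k-1}((\bar\zeta\cdot\xi)g)=(\nu_k/\nu_{k-1})\partial_\xi g$. Since $\bar\zeta\cdot\xi$ and $\zeta\cdot\xi$ have the same modulus,
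$$\frac{\mathcal Q_k(\xi g)}{2\nu_k}=\frac{s^2}{s+1}|\xi|^2|g|_F^2+\frac{s-1}{s(s+1)}|\partial_\xi g|_F^2 .$$
Finally, $|\partial_\xi g|_F^2\le k|\xi|^2|g|_F^2$. ∎

Let $r=e^{-\phi}$ be smooth on $\overline B$, with
$$r\le r_0,\qquad\phi''\ge\mathrm{Id},\qquad|\partial^\gamma\phi|\le C_0r^{-|\gamma|/16}\quad(1\le|\gamma|\le4). \tag{4}$$
For sequences $u=(u_k)_{k\ge0}$ of functions $u_k:B\to\mathcal H_k$, with $u_{-1}=0$, define
$$(\mathsf Nu)_k=(k+1)u_k,\qquad\nabla_k=\nabla-k\nabla\phi,\qquad(\mathcal Du)_k=\nabla_ku_k+b_{k-1}r^{-1}\zeta u_{k-1},$$
and $\mathcal P=\mathcal D\cdot\mathcal D$. We write $|u|^2=\sum|u_k|^2$ and $\|u\|^2=\int_B|u|^2$.

**Proposition 9.** *There are $r_0>0$ and $C$, depending only on $n,B,C_0$, with the following property. Let $u$ and $E=(E_1,\dots,E_n)$ be supported in $\frac12B$, with $\mathsf Nu,\nabla u\in L^2$. If $\mathcal Pu=F+\mathcal D\cdot E$, then*
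$$\|r^{-1}\mathsf N^{3/2}u\|+\|\mathsf N^{1/2}\mathcal Du\|\le C\big(\|F\|+\|r^{-1}\mathsf NE\|\big). \tag{5}$$

*Proof.* **Step 1: finite sequences with $u_k\in C_c^\infty(B)$.** Write $\kappa=k+1$ and
$$g_k=u_k/r,\qquad A_k=\nabla_k\cdot\nabla_k,\qquad X_k=\zeta\cdot\nabla_{k+1}.$$
Then $(\mathcal Pu)_k=A_ku_k+2b_{k-1}X_{k-1}g_{k-1}$. Take adjoints in $L^2(B\times\mathbb S)$, and subtract from $\|\mathcal Pu\|^2$ the nonnegative sum $\sum_k\|A_k^*u_k+2b_k\Pi_kX_{k+1}^*g_{k+1}\|^2$. This gives $\|\mathcal Pu\|^2\ge4S_1+4S_2+S_3$, where
$$\begin{aligned}
S_1&=\sum_k\big(b_k^2\|X_kg_k\|^2-b_{k-1}^2\|\Pi_{k-1}X_k^*g_k\|^2\big),\\
S_2&=\sum_kb_k\operatorname{Re}\big\langle(X_k^*A_{k+1}r-rA_kX_{k+1}^*)g_{k+1},\,g_k\big\rangle,\\
S_3&=\sum_k\big\langle r[A_k^*,A_k]rg_k,\,g_k\big\rangle .
\end{aligned}$$
No projection appears in $S_2$, because $A_k^*u_k$ takes values in $\mathcal H_k$.

We have $X_k^*=-\bar\zeta\cdot(\nabla+\kappa\nabla\phi)$ and $[X_k^*,X_k]=2\kappa\phi''(\zeta,\bar\zeta)\ge4\kappa$. Hence
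$$S_1\ge\sum_k\Big(\int\mathcal Q_k(\nabla g_k+\kappa g_k\nabla\phi)\,dx+4\kappa b_k^2\|g_k\|^2\Big).$$
Since $\mathcal Q_k\ge0$, we may insert the factor $r^{1/2}\le1$ in the integral. With $h=r^{1/4}g_k$, the integral is therefore at least
$$\int\mathcal Q_k\big(\nabla h+(\kappa+\tfrac14)h\nabla\phi\big)\ge\tfrac12\int\mathcal Q_k(\nabla h)-(\kappa+\tfrac14)^2\int\mathcal Q_k(h\nabla\phi).$$
By Lemma 8 and Plancherel's theorem, this is at least $c\kappa\|\nabla h\|^2-C\kappa^3\|h\nabla\phi\|^2$. As $r^{1/4}|\nabla\phi|\le Cr_0^{3/16}$, for small $r_0$ we obtain
$$S_1\ge c\sum_k\big(\kappa\|r^{1/4}\nabla g_k\|^2+\kappa^3\|g_k\|^2\big). \tag{6}$$

Now regard the operators in $S_2$ and $S_3$ as polynomials in $(k,\partial_x)$. The two terms in $S_2$ have the same part of total degree three, with symbol $-r\,\bar\zeta\cdot(i\xi+k\nabla\phi)\,(i\xi-k\nabla\phi)^2$. Their difference has degree at most two. The operator in $S_3$ has degree at most three and vanishes at $k=0$, so it is $k$ times an operator of degree at most two.

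Integrate the second derivatives by parts once. Each coefficient is then $r$ or $r^2$ times a product of derivatives of $\phi$, of total order at most three in $S_2$ and at most four in $S_3$. By (4),
$$|S_2|+|S_3|\le C\sum_k\kappa\int r^{3/4}\big(|\nabla g_k|^2+\kappa^2|g_k|^2\big).$$
For small $r_0$ this is absorbed by (6). Therefore
$$\|r^{-1}\mathsf N^{3/2}u\|+\|\mathsf N^{1/2}\nabla u\|\le C\|\mathcal Pu\|. \tag{7}$$
The left side of (7) controls the left side of (5).

**Step 2: infinite sequences.** Suppose that $u$ has compact support in $B$ and that $\mathsf Nu,\nabla u,\mathcal Pu\in L^2$. Each $u_k$ is then in $H^2$. Apply (7) to $(\vartheta(k/L)u_k)$, where $\vartheta$ is a smooth cutoff equal to one near $0$. For fixed $r$, the commutator with $\mathcal P$ is bounded by tails of $\|\nabla u\|+\|\mathsf Nu\|$. Letting $L\to\infty$ proves (7) for $u$.

**Step 3: the divergence term.** For each $k$, let $w_k\in H_0^1(B)$ solve $(\Delta-\kappa^2r^{-2})w_k=(\nabla\cdot E)_k$. Testing with $r^{-2}w_k$ and using the smallness of $|\nabla r|$ gives
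$$\|r^{-1}\mathsf N\nabla w\|+\|r^{-2}\mathsf N^2w\|\le C\|r^{-1}\mathsf NE\|. \tag{8}$$
Fix $\chi\in C_c^\infty(B)$ equal to one near $\frac12\overline B$. By (4) and (8), both $\mathcal P(\chi w)$ and $\mathcal D\cdot E$ differ from $\nabla\cdot E$ by terms of norm at most $C\|r^{-1}\mathsf NE\|$. Apply Step 2 to $u-\chi w$, and estimate $\chi w$ by (8). ∎

## 4. Proof of Proposition 4

Shrink $B$ so that $\|V_2\|_\infty$ is at most half the first Dirichlet eigenvalue of $B$, and so that $\Delta v=V_2v$ has a pointwise invertible matrix solution $v$ near $\overline B$. Put $Q=V_1-V_2$ and $J=H-G_2$. Off the diagonal,
$$\Delta_yJ=JV_2(y),\qquad\Delta_xJ=V_1(x)J+Q(x)G_2,\qquad J=0\ \text{ for }x\notin D.$$
For $x\in\frac12B$ define the flux
$$\Phi(x)=\int_{\partial B}(J\,\partial_\nu v-\partial_\nu J\,v)\,dS(y).$$
The same flux of $G_2$ equals $v(x)$, so $\Delta\Phi=V_1\Phi+Qv$. **It suffices to prove that $\Phi=0$ near $0$.** By Green's formula, $\Phi(x)$ can be computed on any small sphere around $x$.

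### 4.1. The radii

Choose $t_1>0$ with $D\cap\{x_n\le3t_1\}\subset\frac12B$. For $L\in\mathbb N$ set
$$Z_L(t)=\sum_{l=0}^Le^{-l(t-t_1)},\qquad r(x)=r_0\,e^{-|x|^2}Z_L(x_n)^{-16}.$$
The function $\log Z_L$ is convex and nonnegative. Comparing coefficients of $e^{-l(t-t_1)}$ gives $|Z_L^{(i)}|\le i!\,Z_L^{i+1}$. Thus (4) holds with $C_0$ independent of $L$ and of $r_0\le1$.

On $\{x_n\le t_1\}$ we have $r\le(L+1)^{-16}$. On $\{x_n\ge2t_1\}$, $r$ is bounded below uniformly in $L$. Write $B_x=B(x,r(x))$. Constants in Sections 4.2 and 4.3 are independent of $L$ and of small $r_0$.

### 4.2. The equation for the moments

Let $w(x,y)$ solve $\Delta_yw=wV_2$ for $y\ne x$. Let $\tilde w(x,\cdot)$ be obtained by replacing $w(x,\cdot)$ inside $B_x$ by the harmonic extension of its trace. On the unit sphere define
$$\sigma[w](x,\omega)=r^{n-1}\big(\partial_\nu^{\rm int}\tilde w-\partial_\nu w\big)(x,x+r\omega).$$
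With $c_k=b_0\cdots b_{k-1}$, put
$$(\mathcal T\sigma)_k(\zeta)=\frac{c_k}{k!}\int_{S^{n-1}}\sigma(\omega)(\zeta\cdot\omega)^k\,d\omega,\qquad\mathcal M[w]=\mathcal T\sigma[w].$$
Let $\sigma_k$ be the spherical harmonic component of degree $k$. Schur orthogonality gives
$$|(\mathcal T\sigma)_k|^2=|S^{n-1}|\,\frac{c_k^2}{k!\,d_k\,(n/2)_k}\,\|\sigma_k\|_{L^2}^2 .$$
The fraction equals $\alpha^2/(k+\alpha)^2$ for $n\ge3$, and $1/(8k^2)$ for $n=2$, $k\ge1$. Hence
$$|\mathsf N^s\mathcal T\sigma|\asymp\|\sigma\|_{H^{s-1}(S^{n-1})}. \tag{9}$$

Let $a[w](x,\zeta)$ be the flux of $w$ against $e^{\zeta\cdot(y-x)}$ through $\partial B_x$. Its part of degree $k$ in $\zeta$ is $r^kc_k^{-1}\mathcal M[w]_k$. Under this normalization $\nabla+\zeta$ becomes $\mathcal D$. By Green's formula,
$$e^{\zeta\cdot x}a[w]=\int_{\partial B}\big(w\,\partial_\nu e^{\zeta\cdot y}-e^{\zeta\cdot y}\partial_\nu w\big)\,dS+\int_{B\setminus B_x}wV_2\,e^{\zeta\cdot y}\,dy .$$
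Differentiating in $x_j$ gives
$$\mathcal D_j\mathcal M[w]=\mathcal M[\partial_{x_j}w]+\mathcal E_j[w],\qquad \mathcal E_j[w]=-\mathcal T\big[r^{n-1}(\omega_j+\partial_jr)\,w(x,x+r\omega)V_2(x+r\omega)\big]. \tag{10}$$
This holds in distributions, degree by degree, for $w=J$ and $w=\partial_{x_j}J$. To justify it, mollify the factors of the volume integrand and pass to the limit. The surface term converges in $L^1_{\rm loc}(dx)$, because the maps $x\mapsto x+r(x)\omega$ are uniformly bi-Lipschitz.

Put $u=\mathcal M[J]$ and $E_j=\mathcal E_j[J]$. Two applications of (10) give
$$\mathcal Pu=F+\mathcal D\cdot E,\qquad F=V_1u+Q\,\mathcal M[G_2]+\sum_j\mathcal E_j[\partial_{x_j}J]. \tag{11}$$

### 4.3. Bounds for the sources

Fix $x$. For $h$ harmonic in $B_x$,
$$\int\sigma[G_2]\,h(x+r\omega)\,d\omega=h(x)\,\mathrm{Id}-\int_{B_x}G_2V_2h\,dy.$$
Since $|G_2|\le C|x-y|^{1-n}$, this is bounded by $C\|h(x+r\,\cdot)\|_{L^2(S^{n-1})}$. So $|\mathcal M[G_2]|\le C$ by (9).

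Next let $w$ be $J$ or $\partial_{x_j}J$. For $\psi\in H_0^1(B)$,
$$\int_B\nabla\tilde w\cdot\nabla\psi+\int_{B\setminus B_x}\tilde wV_2\psi=\int_{S^{n-1}}\sigma[w]\,\psi(x+r\omega)\,d\omega .$$
The form on the left is coercive. Scaling and the Sobolev inequality give
$$\|\psi(x+r\,\cdot)\|^2_{H^{1/2}(S^{n-1})}\le Cr^{2-n-1/4}\|\psi\|^2_{H^1(B)},$$
where the loss $1/4$ is needed only for $n=2$.

Subtract from $\tilde w$ the solution of the homogeneous equation with the same values on $\partial B$. That solution is bounded on $\frac34B$, uniformly in $x$ and $r$. The energy estimate for the remainder yields
$$r^{n-1}\|w(x,x+r\,\cdot)\|_{L^2(S^{n-1})}\le Cr^{3/4}\|\sigma[w]\|_{H^{-1/2}}+Cr. \tag{12}$$
By (9), $|\mathsf N\mathcal E_j[w]|\le Cr^{3/4}|\mathsf N^{1/2}\mathcal M[w]|+Cr$. Since $\mathcal M[\nabla_xJ]=\mathcal Du-E$, we conclude that
$$|F|+|r^{-1}\mathsf NE|\le C+Cr^{3/4}\big(|r^{-1}\mathsf N^{3/2}u|+|\mathsf N^{1/2}\mathcal Du|\big). \tag{13}$$

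### 4.4. Conclusion

Let $\chi(x_n)$ equal $1$ for $x_n\le2t_1$ and $0$ for $x_n\ge3t_1$. Since $u$ and $E$ vanish outside $D$, the functions $\chi u$ and $\chi E$ have compact support in $\frac12B$. Apply Proposition 9 to each matrix entry of $\chi u$, using (11).

For fixed $L$, the hypotheses hold and the right side of (5) is finite, because $J$, $\nabla_xJ$ and their $y$-gradients are bounded on the spheres. Fix $r_0$ so small that the last term of (13) is absorbed. The terms containing derivatives of $\chi$ are bounded uniformly in $L$, since $r$ is bounded below on their support. Hence
$$\|r^{-1}\mathsf N^{3/2}\chi u\|\le C\qquad\text{uniformly in }L.$$

Let $B'=\frac12B\cap\{x_n<t_1\}$. By (9), $\sigma[J]\to0$ in $L^2(B'\times S^{n-1})$ as $L\to\infty$. Finally,
$$\Phi(x)=\int_{S^{n-1}}\sigma[J]\,v(x+r\omega)\,d\omega+\int_{B_x}\tilde JV_2v\,dy .$$
By (12), $|\Phi(x)|\le C\|\sigma[J](x,\cdot)\|_{L^2}+Cr(x)$. Since $\Phi$ does not depend on $L$, it vanishes on $B'$. This proves Proposition 4 and Theorem 1. ∎

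## 5. Proof of Theorem 3

The hypotheses on $y_*$ are open, so we may assume $y_*\ne x_0$. Below, $U\Subset\Gamma\setminus\{x_0\}$ is a small neighborhood of $y_*$ near which $q_1,q_2$ are smooth. "Flat" means vanishing to infinite order.

### 5.1. Linearization at a nonzero solution

Fix $f\in\mathcal F$. For the first pair put $A(x,s)=q_1s-F_1(x,s)$ and
$$V=\partial_sA(x,u_f),\qquad a=\partial_s^2A(x,u_f),\qquad b=\partial_s^3A(x,u_f).$$
These are smooth up to $U$. Let $G$ be the Navier inverse of $(-\Delta)^m+V$. A tilde marks the corresponding objects for the second pair, and $\delta c=\tilde c-c$.

Define $\Psi\in L^{p'}(\Omega)$ by $\int\Psi g=\partial_\nu(Gg)(x_0)$. It solves the linearized equation, is smooth up to $U$, and has zero Navier data there. Indeed, it is the weak limit of solutions whose last Navier datum approximates $-\delta_{x_0}$, and local boundary regularity applies, as in [FLLZ, Section 3].

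Let $G_D$ be the Dirichlet inverse of $-\Delta$. Hopf's lemma applied to $G_D^m1$ shows that $\Psi\ne0$. By unique continuation, $\Psi$ is not flat on any open subset of $U$.

Put $w=\Psi a$ and $c=\Psi b$. Let $v_i$ be linearized solutions with inputs of the allowed form, and $W_i=G(wv_i)$. The second and third derivatives of the measurement at $f$ are
$$T_2=-\int wv_1v_2,\qquad T_3=-\int c\,v_1v_2v_3+\sum_{\rm cyc}\int aW_1v_2v_3 .$$
We extend them complex multilinearly. The first derivative, on an input $k$ supported in $U$, is
$$T_1=-\sum_{i<m}\int_Uk_i\,\partial_\nu(-\Delta)^{m-1-i}\Psi\,dS.$$
By hypothesis, $\delta T_1=\delta T_2=\delta T_3=0$.

### 5.2. Boundary layers

Use boundary normal coordinates $(y,t)$. For $\xi\in\mathbb R^{n-1}\setminus0$ let $\mu(y)=|\xi|_y$, and put $z=t/h$. A family has *order $d$ and profile $P_de^{-\mu z}$* if it has an asymptotic expansion
$$\chi(t)\,e^{i\xi\cdot y/h}e^{-\mu z}\sum_{l\ge d}h^lP_l(y,z),\qquad h\to0.$$
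Here $\chi$ is a cutoff and the $P_l$ are polynomials in $z$ with coefficients in $C_c^\infty(U)$. Remainders are measured in $L^\infty$, or in $L^{p'}$ when the family contains the factor $\Psi$.

Let $G_\mu$ be the Dirichlet inverse of $\mu^2-\partial_z^2$ on the half-line. Explicitly,
$$G_\mu(z^le^{-\mu z})=e^{-\mu z}\sum_{i=1}^{l+1}\frac{l!}{i!}(2\mu)^{i-l-2}z^i .$$
Thus $G_\mu^m(z^le^{-\mu z})=R_l(z,1/\mu)e^{-\mu z}$. The polynomial $R_l$ has nonnegative coefficients, is divisible by $1/\mu$, and has degree $l+2m-1$ in $1/\mu$.

We use the following rules.

1. Multiplication by a smooth function $g_0(y)t^l+O(t^{l+1})$ raises the order by $l$ and multiplies the profile by $g_0z^l$.
2. $G$ raises the order by $2m$ and applies $G_\mu^m$ to the profile.
3. The input $(\eta(y)e^{i\xi\cdot y/h},0,\dots)$ gives a solution of order $0$ and profile $\eta e^{-\mu z}$. For $m\ge2$, the input $(0,2\mu h^{-2}\eta e^{i\xi\cdot y/h},0,\dots)$ gives order $0$ and profile $\eta ze^{-\mu z}$.

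Rule 1 is Taylor's formula. For the others, note that after conjugation and rescaling $-h^2\Delta$ is a formal series in $h$ with leading term $\mu^2-\partial_z^2$. Each term preserves polynomials times $e^{-\mu z}$. So Dirichlet problems for $\Delta$ are solved to all orders using $G_\mu$. Then iterate $G=G_D^m-GVG_D^m$.

If the covectors of several families sum to zero and their orders sum to $d$, the integral of their product is $h^{d+1}\big(\iint\prod(\text{profiles})\,dz\,dS+O(h)\big)$. Since the amplitudes $\eta$ are arbitrary, the resulting identities hold pointwise in $y$.

### 5.3. Boundary determination

**Proposition 10.** *Suppose that $a$ is flat at no point of $U$ in case (a), and that $a\ne0$ on $U$ in case (b). Then $\delta V$ and $\delta a$ are flat on $U$.*

*Proof.* Let $\operatorname{ord}$ denote the order of vanishing in $t$, possibly infinite. It is upper semicontinuous in $y$, hence locally constant on a dense open set. By continuity it suffices to work on an open set where the orders of all functions below are constant. Put
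$$\kappa=\operatorname{ord}\Psi\in[1,\infty),\qquad\ell=\operatorname{ord}a<\infty,\qquad j=\operatorname{ord}\delta V,\qquad e=j+2m.$$

Since $\delta v_i=-\tilde G(\delta Vv_i)$, the family $\delta v_i$ has order $e$. The identity
$$\int\delta w\,\tilde v_1\tilde v_2+\int w\,\delta(v_1v_2)=0, \tag{14}$$
with opposite covectors, therefore gives
$$\operatorname{ord}\delta w\ge\kappa+\ell+e. \tag{15}$$

**Case (a).** Since $\delta T_1=0$, all Cauchy data of $\delta\Psi$ vanish. The equation $((-\Delta)^m+\tilde V)\delta\Psi=-\delta V\Psi$ then gives $\operatorname{ord}\delta\Psi=\kappa+e$. From $\delta w=\tilde\Psi\,\delta a+a\,\delta\Psi$ and (15) we get $\operatorname{ord}\delta a\ge\ell+e$. It remains to exclude $j<\infty$.

*Suppose $m\ge2$.* As in [FLLZ], we compare two profiles. Let $d=\kappa+\ell$. For profiles $P_1,P_2$ of $v_1,v_2$, the leading term of (14) reads
$$\theta\int_0^\infty z^{d+e}P_1P_2\,dz=\beta\int_0^\infty z^d\big[P_2G_\mu^m(z^jP_1)+P_1G_\mu^m(z^jP_2)\big]dz .$$
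Here $\theta$ is a Taylor coefficient of $\delta w$, and $\beta\ne0$ is the product of the leading coefficients of $w$ and $\delta V$. The identity holds for every $\mu>0$.

Apply $-\frac12\partial_\mu$ to the identity with $P_1=P_2=e^{-\mu z}$, and subtract the identity with $P_1=ze^{-\mu z}$, $P_2=e^{-\mu z}$. Since $\partial_\mu G_\mu^m=-2m\mu G_\mu^{m+1}$, we obtain
$$\int_0^\infty z^de^{-\mu z}\,G_\mu^{m+1}(z^je^{-\mu z})\,dz=0 .$$
The integrand is positive, a contradiction.

*Suppose $n\ge3$.* Use three inputs in the first component, with $\xi_1+\xi_2+\xi_3=0$. Then
$$0=-\int\delta c\,\tilde v_1\tilde v_2\tilde v_3-\int c\,\delta(v_1v_2v_3)+\sum_{\rm cyc}\int\delta(aW_1)\tilde v_2\tilde v_3+\sum_{\rm cyc}\int aW_1\,\delta(v_2v_3). \tag{16}$$
We have $\delta W_i=\tilde G(\delta(wv_i)-\delta VW_i)$. So the four integrands have orders $d_0,d_1,d_2,d_2$, where
$$d_0=\operatorname{ord}\delta c,\qquad d_1=\operatorname{ord}c+e,\qquad d_2=\kappa+2\ell+2m+e .$$
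Let $d=\min d_i<\infty$. Fix $y$ and normalize $\mu_1+\mu_2+\mu_3=1$. The coefficient of $h^{d+1}$ gives
$$C+\sum_i\rho(1/\mu_i)+\sum_{i<l}\tau(1/\mu_i,1/\mu_l)=0 . \tag{17}$$
The constant $C$ comes from the first term of (16). The polynomial $\rho$ comes from the next two, and $\rho(0)=0$. The polynomial $\tau$ comes from the last term and is divisible by both of its variables.

The $R_l$ have nonnegative coefficients. Hence $\tau\ne0$ if $d=d_2$, and $\rho\ne0$ if $d=d_1<d_2$. In the remaining case $C\ne0$.

Since $n-1\ge2$, the $\mu_i$ can be the sides of any triangle of perimeter one. So (17) is an identity of rational functions of $(\mu_1,\mu_2)$. Expand it in a Laurent series at $(0,0)$. The terms with both exponents negative give $\tau=0$. The remaining negative powers give $\rho=0$, and then $C=0$. This is a contradiction.

**Case (b).** Now $\ell=0$, and $\delta T_1=0$ gives only $\partial_\nu\Delta\delta\Psi=0$. If also $\partial_\nu\delta\Psi=0$, the argument for $n\ge3$ applies unchanged.

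Otherwise $\operatorname{ord}\delta\Psi=1$, and (15) forces $\operatorname{ord}\delta a=0$. The terms $\delta a\,\tilde W_1\tilde v_2\tilde v_3$ in (16) then have order $\kappa+4$, and they contribute to $\rho$ a polynomial of degree $\kappa+3\ge4$. Apart from the term with $\delta c$, only $c\,\delta(v_1v_2v_3)$ can have an order this low. That requires $j=0$, and its contribution to $\rho$ then has degree $3$. So at the lowest order we obtain (17) with $C\ne0$ or $\rho\ne0$, again a contradiction. ∎

### 5.4. Recovering the local Cauchy data

Call $f\in\mathcal F$ *regular* if $a$ is not flat at $y_*$ in case (a), or if $a(y_*)\ne0$ in case (b). For small $\varepsilon$, regular inputs are dense in $\mathcal F$.

To see this, take $k=(k_0,0,\dots)$ with $k_0(y_*)=1$. The map $(x,\lambda)\mapsto(x,u_{f+\lambda k}(x))$ is a local diffeomorphism at $(y_*,0)$. In case (a), if $f+\lambda k$ were irregular for all small $\lambda$, then $\partial_s^2F_1$ would be flat at $(y_*,f_0(y_*))$. This is false for small $\varepsilon$. In case (b), $f$ is regular whenever $f_0(y_*)\ne0$.

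Fix a regular $f$, and shrink $U$ so that the hypothesis of Proposition 10 holds on $\overline U$. For any allowed direction $k$, it also holds for $f+\lambda k$ with $\lambda$ small. So $\delta V$ is flat on $U$ for all these inputs. Differentiating at $\lambda=0$ shows that
$$\tilde a\,\tilde v_k-a\,v_k\quad\text{is flat on }U,$$
where $v_k$ is the linearized solution with input $k$. Now $\delta a$ is flat, $a$ is nowhere flat, and formal power series form an integral domain. Therefore **$\delta v_k$ is flat on $U$.** In case (a), the two linearized equations thus have the same Cauchy data on $U$ for all Navier inputs supported in $U$.

In case (b) we differentiate once more, and find that $\delta\big(G(av_1v_2)\big)$ is flat on $U$. Let $v,\tilde v$ be linearized solutions with the same *arbitrary* smooth Navier data supported in $U$. Green's formula gives $\delta\int a\,v\,v_1v_2=0$. The proof of (15), with $av$ in place of $w$ and $j=\infty$, shows that $\delta(av)$ is flat. Hence $\delta v$ is flat, and the local Cauchy data agree in this case too.

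### 5.5. End of the proof

Corollary 2(i), applied on $U$, gives $V=\tilde V$ in $\Omega$ for every regular $f$. By continuity this holds for all $f\in\mathcal F$. Taking $f=0$ gives $q_1=q_2$.

The derivatives $\partial_\lambda u^1_{\lambda f}$ and $\partial_\lambda u^2_{\lambda f}$ solve the same boundary problem for $0\le\lambda\le1$. Hence $u_f^1=u_f^2$, and the equation gives $F_1=F_2$ on $\mathcal Z$.

If a solution $v_k$ of the linearization at $f=0$ satisfies $v_k(x)\ne0$, then $\mathcal Z$ contains a neighborhood of $(x,0)$. By unique continuation such points $x$ are dense, which proves the assertion about analytic nonlinearities. In case (a) every $x\in\Omega$ has this property. Otherwise the Green function with pole $x$ would have zero Cauchy data on $U$, and so would vanish on $\Omega\setminus\{x\}$. ∎
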